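\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bt}{\mathbb{T}}
\newcommand{\bg}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Fractal uncertainty and Cuntz algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension $d$, which pairs of discrete Cantor sets obey a fractal uncertainty principle. The principle fails exactly when the first limit set contains a translate of a linear subspace and the second contains a translate of its orthogonal complement. The case $d=1$ is due to Dyatlov and Jin, and the case $d=2$, a question of Dyatlov, is due to Cohen. Our criterion holds for every expansive integer matrix and for arbitrary closed invariant subsets of the torus. It yields spectral gaps for open quantum baker's maps. The proof uses a representation of the Cuntz algebra, a transfer operator, and a localization theorem for finite sets of roots of unity.
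\end{abstract}
\maketitle \tableofcontents

\section{Introduction}\label{intr}

A function and its Fourier transform cannot both be concentrated on small sets. For fractal sets, smallness need not mean small volume: holes that recur at every scale can be enough. Statements of this kind are called fractal uncertainty principles, and they are responsible for spectral gaps in open quantum systems \cite{DZ16,BD18,DyJi17}. In several variables holes alone do not suffice, because the Fourier transform takes Lebesgue measure on a subspace $V$ to Lebesgue measure on $V^\perp$. We show that for fractals generated by an integer matrix there is no other obstruction.

The Cuntz algebra $\mathcal O_N$ of \cite{Cun77} is generated by $N$ elements subject to
\begin{equation}\label{eqcuntz}
S_a^*S_b=\delta_{ab}I,\qquad \sum_aS_aS_a^*=I.
\end{equation}
Dutkay and Jorgensen \cite{DJ12} attach a representation of $\mathcal O_N$ to an expansive integer matrix $R$ and a Hadamard pair of digit sets $B,L\subset\bz^d$. They turn invariant sets of frequencies into subspaces invariant under the operators $S_a^*$. With a transfer operator, they then trace any failure of completeness to minimal invariant sets. These may be cycles, or they may lie along translates of an invariant subspace (\cite[Section 4]{DJ12}; see also \cite{CCR96}). We study the uncertainty problem in a similar setting, and use a representation of the same kind to prove submultiplicativity.

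Let $B,L\subset\bz^d$ now be arbitrary nonempty finite sets, and form the discrete Cantor sets
\begin{align*}
B_n&=B+RB+\dots+R^{n-1}B\pmod{R^n\bz^d},\\
L_n&=L+R^TL+\dots+(R^T)^{n-1}L\pmod{(R^T)^n\bz^d}.
\end{align*}
Let $F_n$ be the unitary Fourier transform of $\bz^d/R^n\bz^d$. The problem is to decide when
\begin{equation}\label{eqfup}
\|\one_{L_n}F_n\one_{B_n}\|\leq C\theta^n\quad\mbox{for some $C$, some $\theta<1$ and all $n$}.
\end{equation}
The Hilbert--Schmidt norm gives \eqref{eqfup} when $\#B\cdot\#L<|\det R|$, so the difficulty lies with large digit sets.

The known results concern $R=mI$ and proper subsets $B,L$ of $\{0,\dots,m-1\}^d$. Dyatlov and Jin \cite{DyJi17} proved that \eqref{eqfup} always holds when $d=1$. Dyatlov \cite[Section 6]{Dya19} posed the problem for $d=2$, and Cohen \cite{Coh25a} solved it: \eqref{eqfup} fails exactly when the limit sets contain a pair of orthogonal lines. For $d\geq3$ there are sufficient conditions \cite{HS20,BLT23,Coh25b}. In particular, Cohen's theorem on line porous sets \cite{Coh25b} applies when one of the limit sets contains no line. To our knowledge the characterization has remained open for $d\geq3$, and for general matrices already for $d=2$.

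Our main result (Theorem \ref{thmain} and Corollary \ref{cordigits}) gives the characterization for all $d$ and $R$. Let $X_B$ and $X_L$ be the attractors of the maps $R^{-1}(x+b)$, $b\in B$, and $(R^T)^{-1}(x+l)$, $l\in L$. \emph{Then \eqref{eqfup} fails if and only if there is a linear subspace $V\subset\br^d$ such that $X_B+\bz^d$ contains a translate of $V$ and $X_L+\bz^d$ contains a translate of $V^\perp$.} The Menger sponge, for example, contains many orthogonal lines and still satisfies \eqref{eqfup}. We do not obtain an explicit value of $\theta$.

Several ideas come from earlier work. The reduction to one scale by submultiplicativity is from \cite{DyJi17}; the Cuntz relations give a form of it that holds for arbitrary sets. Cutting down the Fourier support with a multiplier of low degree is the strategy of \cite{Coh25a}, where it rests on bounds for torsion points on plane curves \cite{Rup93,BS02}. In place of those bounds we compare Hilbert functions of a variety and its conjugates, a technique used in \cite{AV09,Mar19} to count torsion cosets.

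The rest of this section sets up the representation. Section 2 proves the localization theorem (Theorem \ref{thloc}), which applies to every function on $(\bz/M\bz)^d$. Section 3 proves the characterization. Section 4 treats functions on $\br^d$, baker's maps and examples.

\begin{definition}\label{defr}
Throughout, $R$ is a $d\times d$ integer matrix whose eigenvalues all have modulus greater than $1$. We put $N=|\det R|$ and $e(t)=e^{2\pi it}$. Subsets of $\bt^d=\br^d/\bz^d$ are identified with periodic subsets of $\br^d$, and their images under $R$ and $R^T$ are taken in $\bt^d$. The closed $\eta$-neighborhood of $X$ is denoted by $X^\eta$. Let
$$G_n=\bz^d/R^n\bz^d,\qquad \widehat G_n=\bz^d/(R^T)^n\bz^d,$$
$$(F_nf)(l)=N^{-n/2}\sum_{a\in G_n}f(a)e(-R^{-n}a\cdot l),\quad(l\in\widehat G_n).$$
For $X,Y\subset\bt^d$ and $x,y\in\bt^d$ put
$$X_n(x)=\{a\in G_n: x+R^{-n}a\in X\},\quad Y_n(y)=\{l\in\widehat G_n: y+(R^T)^{-n}l\in Y\},$$
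$$r_n(X,Y)=\max_{x,y}\|\one_{Y_n(y)}F_n\one_{X_n(x)}\|.$$
The maximum is over finitely many values. It is at most $1$, and it is monotone in $X$ and $Y$.
\end{definition}

\begin{definition}\label{defS}
Let $\ell^2(\bt^d)$ be formed with counting measure. For $n\geq1$ and $a\in\bz^d$ define
$$(S_{n,a}f)(t)=N^{-n/2}e(a\cdot t)f((R^T)^nt),\quad(f\in\ell^2(\bt^d)).$$
Let $P_Y$ be the projection onto $\ell^2(Y)$, and let
$$E_n(X,x)=\sum_{a\in X_n(x)}S_{n,a}S_{n,a}^*.$$
Sums over residue classes are taken over a fixed set of representatives.
\end{definition}

\begin{proposition}\label{prcuntz}
\begin{enumerate}
\item The operators $(S_{n,a})_{a\in G_n}$ satisfy \eqref{eqcuntz}. The projection $S_{n,a}S_{n,a}^*$ depends only on the class of $a$, and $S_{k,a}S_{n,b}=S_{k+n,a+R^kb}$.
\item $r_n(X,Y)=\max_x\|P_YE_n(X,x)\|$.
\item $S_{k,a}^*$ maps $\ell^2(Y)$ into $\ell^2((R^T)^kY)$.
\end{enumerate}
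\end{proposition}

\begin{proof}
The space $\ell^2(\bt^d)$ is the orthogonal sum of the $\ell^2$-spaces of the fibers of $(R^T)^n$. The fiber through $y$ is $\{y+(R^T)^{-n}l:l\in\widehat G_n\}$, and
$$S_{n,a}\delta_{(R^T)^ny}=e(a\cdot y)\,N^{-n/2}\sum_{l\in\widehat G_n}e(R^{-n}a\cdot l)\,\delta_{y+(R^T)^{-n}l}.$$
Up to a unimodular factor, this is the complex conjugate of column $a$ of the unitary matrix $F_n$. The first two statements in (i) follow. It also follows that $P_YE_n(X,x)$ preserves the $\ell^2$-space of this fiber and has norm $\|\one_{Y_n(y)}F_n\one_{X_n(x)}\|$ there, which gives (ii). The product rule is immediate from the definition. Finally $S_{k,a}^*\delta_t$ is a multiple of $\delta_{(R^T)^kt}$, which gives (iii).
\end{proof}

\begin{proposition}\label{prsub}
For all $X,Y\subset\bt^d$ and $k,n\geq1$,
$$r_{k+n}(X,Y)\leq r_k(R^nX,Y)\;r_n(X,(R^T)^kY).$$
\end{proposition}

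\begin{proof}
Fix $x$ and put $x_a=x+R^{-k-n}a$. The vectors $a+R^kb$, with $a\in G_k$ and $b\in G_n$, represent $G_{k+n}$. Such a vector lies in $X_{k+n}(x)$ exactly when $b\in X_n(x_a)$, and in that case $R^nx+R^{-k}a\in R^nX$. Hence, with $A=(R^nX)_k(R^nx)$,
$$E_{k+n}(X,x)=\sum_{a\in A}S_{k,a}E_n(X,x_a)S_{k,a}^*.$$
Let $Y'=(R^T)^kY$. Proposition \ref{prcuntz}(iii) gives $P_YS_{k,a}=P_YS_{k,a}P_{Y'}$. By the Cuntz relations,
$$P_YE_{k+n}(X,x)=P_YE_k(R^nX,R^nx)\sum_{a\in A}S_{k,a}\,P_{Y'}E_n(X,x_a)\,S_{k,a}^*.$$
The isometries $S_{k,a}$ have orthogonal ranges, so the last sum has norm at most $r_n(X,Y')$.
\end{proof}

\section{Subtori associated to irreducible sets}

We now study the Fourier support of a single function on $\bz_M^d=(\bz/M\bz)^d$, viewed as a finite set of roots of unity. We consider sets which cannot be split by polynomials of low degree. Such a set turns out to lie on a variety invariant under a power map, and therefore on a coset of a subtorus.

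In this section $p$ is a prime and $M$ is a positive integer not divisible by $p$. Constants depend only on $d$ and $p$. Polynomials belong to $\overline\bq[z_1,\dots,z_d]$, and varieties are closed subsets of $\bg=(\overline\bq^{\,*})^d$. We write $\Omega_M$ for the set of points of $\bg$ whose coordinates are $M$-th roots of unity.

\begin{definition}\label{defirr}
For $A\subset\bg$, let $I_t(A)$ be the space of polynomials of degree at most $t$ that vanish on $A$. Let $h(A,t)$ be its codimension in the space of all polynomials of degree at most $t$.

A nonempty set $\Sigma\subset\Omega_M$ is \emph{$T$-irreducible} if, whenever a product $Q_1Q_2$ of degree at most $T$ vanishes on $\Sigma$, one of the factors vanishes on $\Sigma$. A subset $A\subset\Sigma$ is \emph{$t$-dense} if $I_t(A)=I_t(\Sigma)$.

A subspace $V\subset\br^d$ is \emph{rational} if it is spanned by integer vectors. Its \emph{height} $\hgt(V)$ is the covolume of $V\cap\bz^d$ in $V$, with $\hgt(\{0\})=1$. The height is the length of an integer Pl\"ucker vector of $V$. So $\hgt(V)\geq1$, and only finitely many $V$ have height below a given bound.
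\end{definition}

\begin{theorem}\label{thirr}
There are constants $C_1,c_1>0$ with the following property. If $\delta$ is a positive integer and $\Sigma\subset\Omega_M$ is $C_1\delta$-irreducible, then there is a rational subspace $V$, of some codimension $k$, such that:
\begin{enumerate}
\item the monomial $z^a$ is constant on $\Sigma$ for every $a\in V\cap\bz^d$;
\item every point of $V$ is within distance $C_1\delta$ of $V\cap\bz^d$;
\item $c_1\delta^k\hgt(V)\leq\#\Sigma\leq M^k$.
\end{enumerate}
\end{theorem}

We will use the upper bound of Chardin \cite{Cha89} and the lower bound of Chardin and Philippon \cite[Corollaire 3]{CP99} for Hilbert functions, in the form in which they are applied in \cite{AV09,Mar19}. The degree of a variety is the sum of the degrees of the closures of its components in $\mathbb P^d$.

\begin{theorem}\label{thcp}
Let $W\subset\bg$ be the common zero set of a family of polynomials of degree at most $u$, where $u\geq1$. Let $Z$ be a union of irreducible components of $W$, all of dimension $k$. Then, for integers $t\geq du$,
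$$\binom{t-du+k}{k}\deg Z\leq h(Z,t)\leq\binom{t+k}{k}\deg Z.$$
\end{theorem}

The published lower bound is slightly stronger, with $(d-k)(u-1)$ in place of $du$. The next lemma is classical (compare \cite{Hin88}), and we include a proof.

\begin{lemma}\label{lemtorus}
Let $Z\subset\bg$ be an irreducible variety that contains $(1,\dots,1)$. If $z\mapsto z^q=(z_1^q,\dots,z_d^q)$ maps $Z$ into itself for some integer $q\geq2$, then $Z$ is a subtorus.
\end{lemma}

\begin{proof}
We pass to complex points. In the ring of convergent power series at $0\in\bc^d$, with maximal ideal $\mathfrak m$, let $J$ be the ideal generated by the functions $P(\exp v)$, where $P$ vanishes on $Z$. It is stable under $g(v)\mapsto g(qv)$, and this operator multiplies forms of degree $i$ by $q^i$. So each homogeneous part of an element of $J$ lies in $J+\mathfrak m^j$ for all $j$. By Krull's theorem it lies in $J$. Thus $\{v:\exp v\in Z\}$ agrees near $0$ with a complex cone.

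For $v$ in this cone, analytic continuation gives $\exp(\bc v)\subset Z$. The Zariski closure of $\exp(\bc v)$ is a connected algebraic subgroup, hence a subtorus. So a neighborhood of $(1,\dots,1)$ in $Z$ is covered by the subtori contained in $Z$, of which there are countably many. By Baire's theorem one of them has interior points in $Z$. It equals $Z$ because $Z$ is irreducible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thirr}]
Put $\kappa=4d^2p$, $\delta_j=\kappa^j\delta$ and $C_1=3(d+1)^2\kappa^{d+1}$. Let $W_t\subset\bg$ be the common zero set of $I_t(\Sigma)$. These varieties contain $\Sigma$ and decrease as $t$ grows. We make two observations.

(a) \emph{If $\Sigma$ is the union of at most $3(d+1)^2$ sets, then one of them is $\delta_{d+1}$-dense.} Otherwise each set has a polynomial of degree at most $\delta_{d+1}$ that vanishes on it but not on $\Sigma$. The product has degree at most $C_1\delta$ and vanishes on $\Sigma$. Repeated use of irreducibility gives a contradiction.

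(b) \emph{Let $Z'\subset Z$ be unions of $k$-dimensional components of $W_u$, and let $t=4d^2u$. If $Z\subset W_t$ and $\Sigma\cap Z'$ is $t$-dense, then $I_t(Z')=I_t(\Sigma)$ and $\deg Z'\geq\frac34\deg Z$.} Indeed,
$$I_t(Z')\subset I_t(\Sigma\cap Z')=I_t(\Sigma)\subset I_t(Z)\subset I_t(Z').$$
So $h(Z',t)=h(Z,t)$, and Theorem \ref{thcp} gives
$$\frac{\deg Z'}{\deg Z}\geq\prod_{i=1}^k\Big(1-\frac{du}{t+i}\Big)\geq1-\frac{d^2u}{t}=\frac34.$$

\emph{Step 1: one component carries a dense subset.} For $s\in\Sigma$, let $\dim_sW$ be the largest dimension of a component of $W$ through $s$. The $d+2$ numbers $\dim_sW_{\delta_j}$, $0\leq j\leq d+1$, are nonincreasing and lie in $\{0,\dots,d\}$. Hence $\Sigma$ is covered by the sets
$$A_{j,k}=\{s\in\Sigma:\dim_sW_{\delta_j}=\dim_sW_{\delta_{j+1}}=k\},\quad(0\leq j,k\leq d).$$
Let $\mathcal Z_{j,k}$ be the family of $k$-dimensional components of $W_{\delta_j}$ that are contained in $W_{\delta_{j+1}}$. A $k$-dimensional component of $W_{\delta_{j+1}}$ through a point of $A_{j,k}$ is also a component of $W_{\delta_j}$. So $\mathcal Z_{j,k}$ covers $A_{j,k}$.

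Order $\mathcal Z_{j,k}$ and divide it into three subfamilies: the longest initial segment with at most half of the total degree, the next component, and the rest. The last subfamily also has at most half of the total degree. Intersect $A_{j,k}$ with the union of each subfamily. By (a), one of the resulting sets, for some $j$ and $k$, is $\delta_{d+1}$-dense. By (b), it comes from the middle subfamily.

Fix these $j,k$ and put $u=\delta_j$ and $t=4d^2u$, so that $pt=\delta_{j+1}$. We have found a $k$-dimensional component $Z_0$ of $W_u$ such that $Z_0\subset W_{pt}$ and $A_0=A_{j,k}\cap Z_0$ is $t$-dense. In particular $A_0\neq\emptyset$.

\emph{Step 2: the component is invariant.} Choose an automorphism $\sigma$ of $\overline\bq$ that raises all $M$-th roots of unity to the power $p$. Define $\psi(z)=\sigma^{-1}(z^p)$ on $\bg$. The map $\psi$ fixes every point of $\Sigma$. Since $z\mapsto z^p$ is a finite morphism, $\psi$ takes irreducible varieties onto irreducible varieties of the same dimension.

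Let $P\in I_t(\Sigma)$, and let $P^\sigma$ be obtained by applying $\sigma$ to the coefficients. The polynomial $P^\sigma(z^p)=\sigma(P(\psi z))$ belongs to $I_{pt}(\Sigma)$. Therefore $\psi(W_{pt})\subset W_t$.

Thus $Z_1=\psi(Z_0)$ is irreducible of dimension $k$, and $A_0\subset Z_1\subset W_t\subset W_u$. Since $W_u$ has dimension $k$ at the points of $A_0$, the variety $Z_1$ is a component of $W_u$. By (b), each of $Z_0$ and $Z_1$ has at least three quarters of the degree of $Z_0\cup Z_1$. Hence $Z_1=Z_0$.

Take $i\geq1$ such that $\sigma^i$ is trivial on a finite Galois extension of $\bq$ over which $Z_0$ is defined and which contains the $M$-th roots of unity. Put $q=p^i$. Since $\psi^i(Z_0)=Z_0$, the map $z\mapsto z^q$ preserves $Z_0$. It also fixes any chosen point $s_0\in A_0$. By Lemma \ref{lemtorus}, $Z_0=s_0H$ for a subtorus $H$. Write
$$H=\{z:z^a=1\mbox{ for all }a\in\Lambda\},\qquad\Lambda=V\cap\bz^d,$$
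where $V$ is rational of codimension $k$.

\emph{Step 3: $\Lambda$ has short generators.} Let $P\in I_u(Z_0)$, and group its monomials by the classes of their exponents modulo $\Lambda$. Distinct characters of $H$ are linearly independent, so each group vanishes at $s_0$. Hence $P$ vanishes on $s_0H'$, where
$$H'=\{z:z^a=1\mbox{ for all }a\in\Lambda\mbox{ with }\|a\|_1\leq2u\}.$$
Since $I_u(\Sigma)\subset I_u(Z_0)$, we get $Z_0\subset s_0H'\subset W_u$. As $Z_0$ is a component of $W_u$, the group $H'$ has dimension $k$. So $\Lambda$ contains $d-k$ independent vectors with $\|a\|_1\leq2u$.

The parallelepiped they span contains a fundamental domain for $\Lambda$ in $V$, and its points satisfy $\|v\|_1\leq2du\leq t$. This proves (ii). It also shows that $\Lambda$ is generated by vectors $a$ with $\|a\|_1\leq t$. Write such a vector as $a_+-a_-$, the difference of its positive and negative parts. The binomial $z^{a_+}-s_0^az^{a_-}$ has degree at most $t$ and vanishes on $A_0$, so it vanishes on $\Sigma$. This proves (i), and also $\#\Sigma\leq\#(H\cap\Omega_M)=M^k$.

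\emph{Step 4: counting.} By (b), $\#\Sigma\geq h(\Sigma,t)=h(Z_0,t)$. The last number counts the classes modulo $\Lambda$ of the exponents of the monomials of degree at most $t$. There are at least $t^d/d!$ such exponents. One class contains at most as many of them as $\Lambda$ has points in the ball of radius $2t$. Using the fundamental domain above, this number is at most $(6t)^{d-k}/\hgt(V)$. So (iii) holds with $c_1=1/(6^dd!)$.
\end{proof}

For $f$ on $\bz_M^d$ write $\widehat f(l)=M^{-d/2}\sum_af(a)e(-a\cdot l/M)$. For a rational subspace $V$ of codimension $k$, let $V^\perp_M$ be the image of $V^\perp\cap\bz^d$ in $\bz_M^d$. This subgroup has $M^k$ elements. It is the annihilator of $V\cap\bz^d$, because $V\cap\bz^d$ is a direct summand of $\bz^d$.

\begin{theorem}\label{thloc}
There are constants $C_2,c_2>0$ with the following property. For every nonzero function $f$ on $\bz_M^d$ and every $0<\epsilon\leq\frac12$ there is a rational subspace $V$ such that:
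\begin{enumerate}
\item some translate of $V$ lies in the $C_2\epsilon\log(1/\epsilon)$-neighborhood of the set $M^{-1}\supp f\subset\bt^d$;
\item $\supp\widehat f$ contains a proportion at least $c_2\epsilon^d\hgt(V)$ of some coset of $V^\perp_M$.
\end{enumerate}
In particular $\hgt(V)\leq c_2^{-1}\epsilon^{-d}$.
\end{theorem}

\begin{proof}
If $\epsilon M<1$ we can take $V=\{0\}$, so assume $\epsilon M\geq1$. Identify $l\in\bz_M^d$ with $z_l=(e(l_1/M),\dots,e(l_d/M))\in\Omega_M$, and let $\Sigma_0=\supp\widehat f$.

Suppose $\Sigma_i$ has been defined. If it is $C_1\lfloor\epsilon M\rfloor$-irreducible, we stop. Otherwise let $u_i\leq\epsilon M$ be the least positive integer for which $\Sigma_i$ is not $C_1u_i$-irreducible. There are then two polynomials of degree at most $C_1u_i$ whose supports in $\Sigma_i$ are nonempty and disjoint. Let $\Sigma_{i+1}$ be the smaller support, and let $Q_i$ be the corresponding polynomial. Since $\#\Sigma_{i+1}\leq\frac12\#\Sigma_i$, the process stops at some nonempty set $\Sigma$.

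We estimate the degree of $Q=\prod_iQ_i$. For each step $i$ there is $k_i\in\{1,\dots,d\}$ with
$$c_1(u_i/2)^{k_i}\leq\#\Sigma_i\leq M^{k_i}.$$
If $u_i=1$, take $k_i=d$. If $u_i\geq2$, apply Theorem \ref{thirr} with $\delta=u_i-1$; the codimension is not $0$ because $\#\Sigma_i\geq2$.

Fix $k$ and number the steps with $k_i=k$ by $j=0,1,\dots$. At the $j$-th of them $\#\Sigma_i\leq2^{-j}M^k$, so $u_i\leq2c_1^{-1}2^{-j/d}M$. Therefore
$$\deg Q\leq C_1dM\sum_{j\geq0}\min\{\epsilon,\,2c_1^{-1}2^{-j/d}\}\leq C\epsilon\log(1/\epsilon)\,M.$$

Apply Theorem \ref{thirr} to $\Sigma$ with $\delta=\lfloor\epsilon M\rfloor\geq\epsilon M/2$, and let $V$ be the resulting subspace, of codimension $k$. Then $\Sigma$ lies in one coset of $V_M^\perp$, and $\#\Sigma\geq c_1(\epsilon/2)^k\hgt(V)M^k$. This gives (ii).

Write $Q=\sum_bq_bz^b$ and put $g(a)=\sum_bq_bf(a+b)$. Then $\widehat g(l)=Q(z_l)\widehat f(l)$ has support $\Sigma$. By Fourier inversion and Theorem \ref{thirr}(i), $|g|$ is invariant under translation by $V\cap\bz^d$. So $\supp g$ contains a translate of this lattice. Every point of $\supp g$ is within distance $\deg Q$ of $\supp f$. Together with Theorem \ref{thirr}(ii), this gives (i).
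\end{proof}

\section{Subspaces associated to invariant pairs}

By Proposition \ref{prsub}, the uncertainty principle for invariant sets can fail only if there is an exactly localized function at every scale. Theorem \ref{thloc} attaches a subspace to each of these functions. In this section we use the dynamics to pass from positive density along the orthogonal subspace to a whole translate of it.

\begin{definition}\label{defpair}
An \emph{invariant pair} $(X,Y)$ consists of nonempty closed subsets of $\bt^d$ with $RX\subset X$ and $R^TY\subset Y$. A linear subspace $V\subset\br^d$ is an \emph{obstruction} for $(X,Y)$ if $X$ contains a translate of $V$ and $Y$ contains a translate of $V^\perp$. The subspaces $\{0\}$ and $\br^d$ are allowed.

A subspace $V$ is \emph{periodic} for an invertible matrix $A$ if $A^\ell V=V$ for some $\ell\geq1$. Equivalently, $V^\perp$ is periodic for $A^T$.
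\end{definition}

\begin{theorem}\label{thmain}
For an invariant pair $(X,Y)$ the following are equivalent.
\begin{enumerate}
\item There is $\theta<1$ such that, for every compact set $K\subset\br^d$,
$$r_n\big(X+R^{-n}K,\;Y+(R^T)^{-n}K\big)\leq C_K\theta^n,\quad(n\geq1).$$
\item $r_n(X,Y)<1$ for some $n$.
\item There is no obstruction for $(X,Y)$.
\item There is no obstruction for $(X,Y)$ that is rational and periodic for $R$.
\end{enumerate}
\end{theorem}

Three lemmas precede the proof. For a rational subspace $V$, let $\nu_V$ be the Haar probability measure of the image of $V$ in $\bt^d$. Its Fourier transform is the indicator function of $V^\perp\cap\bz^d$. We will often use the following fact. If probability measures $\nu_i$ converge weakly to $\nu$, if $x_i\to x$, and if $X$ is closed, then
\begin{equation}\label{eqport}
\nu(X-x)\geq\limsup_i\nu_i(X-x_i).
\end{equation}

\begin{lemma}\label{lemnear}
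For every closed $X\subset\bt^d$ there is $\eta>0$ such that each rational subspace with a translate in $X^\eta$ has a translate in $X$.
\end{lemma}

\begin{proof}
Suppose $x_i+V_i\subset X^{1/i}$, where $V_i$ is rational and has no translate in $X$. Pass to a subsequence for which $x_i\to x$ and for which $U=\sum_iV_i$ has the least possible dimension. An integer vector orthogonal to infinitely many $V_i$ is then orthogonal to $U$. Hence $\nu_{V_i}\to\nu_U$. By \eqref{eqport}, $x+U\subset X^\eta$ for all $\eta>0$. So $x+V_i\subset x+U\subset X$, a contradiction.
\end{proof}

\begin{lemma}\label{lemsml}
Let $A$ be an invertible rational matrix, $V$ a rational subspace, and $\mathcal N$ an infinite set of positive integers. There are an infinite set $\mathcal N'\subset\mathcal N$ and a rational subspace $U$, periodic for $A$, such that:
\begin{enumerate}
\item $A^nU\subset V$ for all $n\in\mathcal N'$;
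\item if $a\notin U$, then $A^na\in V$ for only finitely many $n\in\mathcal N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an infinite $\mathcal N'\subset\mathcal N$ for which $U=\bigcap_{n\in\mathcal N'}A^{-n}V$ has the largest dimension. Then $U$ is unchanged when $\mathcal N'$ is replaced by an infinite subset. This gives (i) and (ii).

The Skolem--Mahler--Lech theorem \cite{Lec53} states that the zero set of a linear recurrence sequence in characteristic zero is the union of a finite set and finitely many infinite arithmetic progressions. Apply it to $\sum_{i,j}(A^nu_i\cdot w_j)^2$, where $(u_i)$ and $(w_j)$ are bases of $U$ and $V^\perp$. After shrinking $\mathcal N'$, we may assume that it lies in a progression, of difference $\ell$, on which $A^nU\subset V$. Then $A^\ell U\subset A^{-n}V$ for all $n\in\mathcal N'$. So $A^\ell U\subset U$, and equality holds by dimension.
\end{proof}

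\begin{lemma}\label{lemtransfer}
Let $Y\subset\bt^d$ be closed with $R^TY\subset Y$, and let $W$ be a rational subspace that is periodic for $R^T$. If $\nu_W(Y-y)>0$ for some $y$, then $Y$ contains a translate of $W$.
\end{lemma}

\begin{proof}
Let $A$ be a power of $R^T$ with $AW=W$. It acts as a surjective endomorphism of the image $H$ of $W$ in $\bt^d$. The transfer operator
$$(\mathcal Lg)(t)=\frac1{\#(H\cap\ker A)}\sum_{s\in H,\ As=t}g(s)$$
is a contraction on $L^2(\nu_W)$. The kernel of $A^j$ in $H$ contains the image of $A^{-j}(W\cap\bz^d)$, so it becomes dense in $H$ as $j\to\infty$. Hence each nontrivial character of $H$ is annihilated by $\mathcal L^j$ for large $j$. It follows that $\mathcal L^jg\to\int g\,d\nu_W$ in $L^2(\nu_W)$ for every $g$.

Let $E=H\cap(Y-y)$. The function $\mathcal L^j\one_E$ vanishes off $A^jE$ and tends to a positive constant. So $\nu_W(A^jE)\to1$. Also $A^jE\subset Y-A^jy$. If $y'$ is a limit point of $(A^jy)$ in $\bt^d$, then \eqref{eqport} gives $\nu_W(Y-y')=1$. Since $Y$ is closed, $y'+W\subset Y$.
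\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain}]
The implications (i)$\Rightarrow$(ii) and (iii)$\Rightarrow$(iv) are immediate.

(ii)$\Rightarrow$(i). Let $r_k(X,Y)=\theta^k$ with $0<\theta<1$. Suppose a subset of $G_k$ has the form $(X^\eta)_k(x)$ for arbitrarily small $\eta$, with $x$ depending on $\eta$. By compactness it is contained in some $X_k(x')$. The same holds for $Y$, and there are only finitely many subsets. So $r_k(X^\eta,Y^\eta)=\theta^k$ for some $\eta>0$.

By repeated use of Proposition \ref{prsub} and invariance, the left side in (i) is at most
$$\prod_{i=1}^{\lfloor n/k\rfloor}r_k\big(X+R^{-ik}K,\;Y+(R^T)^{(i-1)k-n}K\big).$$
Since $R^{-j}\to0$, the two sets lie in $X^\eta$ and $Y^\eta$ except for a number of indices $i$ bounded independently of $n$. This proves (i).

(ii)$\Rightarrow$(iv). Suppose $V$ is rational, $R^\ell V=V$, $x+V\subset X$ and $y+V^\perp\subset Y$. Let $n$ be a multiple of $\ell$, and let $f$ be the indicator function of the image of $V\cap\bz^d$ in $G_n$. Then $f$ is supported in $X_n(x)$. If $F_nf(l)\neq0$, then $(R^T)^{-n}l$ has integer inner product with every vector of $V\cap\bz^d$, so it lies in $V^\perp+\bz^d$. Thus $F_nf$ is supported in $Y_n(y)$, and $r_n(X,Y)=1$. For any $k$, Proposition \ref{prsub} now gives $1=r_{k\ell}(X,Y)\leq r_k(X,Y)^\ell$. So (ii) fails.

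(iv)$\Rightarrow$(iii). Let $V$ be an obstruction. The closure of its image in $\bt^d$ is a subtorus, so after enlarging $V$ we may assume that it is rational. Apply Lemma \ref{lemsml} to $R^T$, $V^\perp$ and the set of all positive integers, obtaining $U$ and $\mathcal N'$. A vector $a$ is orthogonal to $R^nV$ exactly when $(R^T)^na\in V^\perp$. Hence $\nu_{R^nV}\to\nu_{U^\perp}$ along $\mathcal N'$.

The set $X$ contains a translate of each $R^nV$, so by \eqref{eqport} it contains a translate of $U^\perp$. The set $Y$ contains a translate of $(R^T)^nU\subset V^\perp$ for $n\in\mathcal N'$. By invariance and periodicity it contains a translate of $U$. So $U^\perp$ is a rational periodic obstruction.

(iv)$\Rightarrow$(ii). Suppose $r_n(X,Y)=1$ for all $n$. For each $n$ there are then points $x_n,y_n$ and a nonzero $f_n$ supported in $X_n(x_n)$, with $F_nf_n$ supported in $Y_n(y_n)$.

Put $M=N^n$. The matrix $MR^{-n}$ has integer entries, and $a\mapsto MR^{-n}a$ embeds $G_n$ in $\bz_M^d$. Transport $f_n$ by this embedding and extend it by zero to a function $g_n$. Then $\widehat{g_n}(l)$ is a constant multiple of $F_nf_n(l)$. So, in $\bt^d$,
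\begin{equation}\label{eqsupp}
M^{-1}\supp g_n\subset X-x_n,\qquad(R^T)^{-n}\supp\widehat{g_n}\subset Y-y_n.
\end{equation}

Fix a prime $p\nmid N$. Take $\eta$ from Lemma \ref{lemnear}, and fix $\epsilon\leq\frac12$ with $C_2\epsilon\log(1/\epsilon)\leq\eta$. Apply Theorem \ref{thloc} to each $g_n$. The resulting subspaces have bounded height, so one subspace $V$ occurs for all $n$ in an infinite set $\mathcal N$. By \eqref{eqsupp} and the choice of $\eta$, the set $X$ contains a translate of $V$.

Let $\nu_n$ be the uniform probability measure on the finite subgroup of $\bt^d$ given by $(R^T)^{-n}(V^\perp\cap\bz^d)$. It is the image of the uniform measure on $V_M^\perp$ under the homomorphism $l\mapsto(R^T)^{-n}l$. By Theorem \ref{thloc}(ii) and \eqref{eqsupp}, there are points $y_n'$ with
\begin{equation}\label{eqdens}
\nu_n(Y-y_n')\geq c_2\epsilon^d,\quad(n\in\mathcal N).
\end{equation}

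Fix $a\in\bz^d$. The Fourier coefficient $\widehat{\nu_n}(a)$ is $1$ if $R^{-n}a$ has integer inner products with a fixed basis of $V^\perp\cap\bz^d$, and it is $0$ otherwise. Since $R^{-n}a\to0$, for large $n$ this condition means $R^{-n}a\in V$. Apply Lemma \ref{lemsml} to $R^{-1}$, $V$ and $\mathcal N$. We obtain a rational subspace $U$, periodic for $R$, such that $\nu_n\to\nu_{U^\perp}$ along $\mathcal N'$.

By \eqref{eqdens} and \eqref{eqport}, $\nu_{U^\perp}(Y-y)>0$ for some $y$. Lemma \ref{lemtransfer} shows that $Y$ contains a translate of $U^\perp$. For $n\in\mathcal N'$ we have $U\subset R^nV$, so $X$ contains a translate of $U$. Thus (iv) fails.
\end{proof}

\begin{corollary}\label{cordigits}
Let $B,L\subset\bz^d$ be nonempty finite sets, and put $X=X_B+\bz^d$ and $Y=X_L+\bz^d$. If there is no obstruction for $(X,Y)$, then \eqref{eqfup} holds. If there is one, then $\inf_n\|\one_{L_n}F_n\one_{B_n}\|>0$.
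\end{corollary}

\begin{proof}
We have $R^nX_B=X_B+B+RB+\dots+R^{n-1}B$, and similarly for $L$. In particular $(X,Y)$ is an invariant pair. For $x_0\in X_B$ this identity gives $B_n\subset X_n(R^{-n}x_0)$. For any $x\in\br^d$ it gives
$$X_n(x)\subset B_n+\big((X_B-R^nx)\cap\bz^d\big).$$
So $X_n(x)$ is covered by a number of translates of $B_n$ that is bounded independently of $n$ and $x$. The same holds for $L$. Translating $B_n$ or $L_n$ does not change the norm in \eqref{eqfup}. Hence
$$\|\one_{L_n}F_n\one_{B_n}\|\leq r_n(X,Y)\leq C\|\one_{L_n}F_n\one_{B_n}\|,$$
and Theorem \ref{thmain} applies.
\end{proof}

\section{Beyond discrete Cantor sets}

The estimate in Theorem \ref{thmain} is uniform over translates of the grids, and it allows the sets to be thickened. It therefore passes to functions on $\br^d$ and to open quantum maps. After proving this, we work out the criterion in three examples.

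\begin{proposition}\label{prcont}
Let $(X,Y)$ be an invariant pair with no obstruction, and let $K\subset\br^d$ be compact. Put $X'=X+R^{-n}K$ and $Y'=Y+(R^T)^{-n}K$. If $f\in L^2(\br^d)$ vanishes off $X'$, then
$$\int_{\{\xi\,:\,(R^T)^{-n}\xi\in Y'\}}|\widehat f(\xi)|^2\,d\xi\leq C_K^2\theta^{2n}\|f\|^2,$$
where $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$, and $C_K,\theta$ are as in Theorem \ref{thmain}.
\end{proposition}

\begin{proof}
The Zak transform
$$Zf(x,\xi)=\sum_{k\in\bz^d}f(x+k)e(-\xi\cdot(x+k))=\sum_{k\in\bz^d}\widehat f(\xi+k)e(k\cdot x)$$
is an isometry into $L^2(\bt^d\times[0,1)^d)$. For almost every $(x,\xi)$, the function $g(a)=Zf(x+R^{-n}a,\xi)$ on $G_n$ is supported in $X_n'(x)$, and
$$F_ng(l)=N^{n/2}\sum_{k\in l+(R^T)^n\bz^d}\widehat f(\xi+k)e(k\cdot x).$$
With $y=(R^T)^{-n}\xi$ we have $\|\one_{Y'_n(y)}F_ng\|^2\leq r_n(X',Y')^2\|g\|^2$. Integrate in $x$ and $\xi$, and divide by $N^n$.
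\end{proof}

\begin{definition}\label{defbaker}
Let $R=mI$ and $\emptyset\neq B\subset\{0,\dots,m-1\}^d$. Fix a smooth function $\chi$ with values in $[0,1]$ and compact support in $(0,1)^d$. Put $M=m^n$ and $M'=m^{n-1}$. For $f$ on $\bz_M^d$ and $i\in\{0,\dots,M'-1\}^d$, let $(\Pi_bf)(i)=f(i+M'b)$. Let $\chi_n$ be multiplication by $\chi(i/M')$. Following \cite{DyJi17}, the \emph{open quantum baker's map} is the contraction
$$U_n=\sum_{b\in B}F_n^*\,\Pi_b^*\,\chi_nF_{n-1}\chi_n\,\Pi_b.$$
\end{definition}

\begin{corollary}\label{corgap}
Let $X=X_B+\bz^d$. If there is no obstruction for $(X,X)$, then the spectral radii of the operators $U_n$ have upper limit less than $1$.
\end{corollary}

\begin{proof}
We adapt the propagation argument of \cite{DyJi17}. Fix $\gamma\in(0,1)$. Call a quantity negligible if it is $O(M^{-s})$ for every $s$. For $b\in B$, the entry of $U_n$ in row $j$ and column $i+M'b$ has modulus
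$$(MM')^{-d/2}\chi(i/M')\,\Big|\sum_{l\in\bz^d}\chi(l/M')\,e\big(l\cdot(j/M-i/M')\big)\Big|.$$
The other columns vanish. By Poisson summation, the entry is negligible unless $j/M$ is within $M^{-\gamma}$ of $i/M'$ in $\bt^d$. Discarding the entries that fail this condition changes $U_n^n$ negligibly.

Consider a chain $j_0,\dots,j_n$ of indices joined by remaining nonzero entries, and put $x_k=j_k/M\in[0,1)^d$. For $k<n$ there is $b_k\in B$ with $mx_k-b_k\in\supp\chi$. Since $\supp\chi$ avoids the boundary of the cube, $x_k=(x_{k+1}+b_k)/m+O(M^{-\gamma})$ holds in $\br^d$. So $x_0\in X^\eta$ with $\eta=CM^{-\gamma}$.

Let $D=\{j:j/M\in X^\eta\}$. We have shown that $U_n^n(I-\one_D)$ is negligible. The matrix $F_nU_nF_n^*$ is the transpose of $U_n$, so $(I-\one_D)F_nU_n^n$ is negligible too. The set $D$ is covered by $O(M^{d(1-\gamma)})$ translates of $B_n$. By Corollary \ref{cordigits}, up to a negligible error,
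$$\|U_n^{2n}\|\leq\|\one_DF_n^*\one_D\|\leq CM^{2d(1-\gamma)}\theta^n.$$
Take $2n$-th roots, let $n\to\infty$, and then let $\gamma\to1$. The upper limit of the spectral radii is at most $\theta^{1/2}$.
\end{proof}

\begin{example}\label{exmenger}
Let $d=3$ and $R=3I$. Let $B=L$ consist of the $20$ vectors in $\{0,1,2\}^3$ with at most one coordinate equal to $1$. Then $X_B$ is the Menger sponge. The set $X=X_B+\bz^3$ contains the three coordinate axes, so it is not line porous. The Hilbert--Schmidt bound gives nothing, because $20^2>27$.

No point of $X$ has two coordinates in $(\frac13,\frac23)$. Every plane projects onto one of the coordinate planes, so $X$ contains no plane. In $\br^3$ one of $V$ and $V^\perp$ has dimension at least two. So there is no obstruction, \eqref{eqfup} holds, and the associated baker's maps have a spectral gap.
\end{example}

\begin{example}\label{exshear}
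Let $R=\left[\begin{smallmatrix}2&0\\1&2\end{smallmatrix}\right]$, the matrix studied in \cite[Section 4]{DJ12}. Its only periodic line is the vertical axis. So an invariant pair of proper subsets of $\bt^2$ violates the uncertainty principle exactly when $X$ contains a vertical circle and $Y$ contains a horizontal one. One such set is $Y=\bt\times\{\frac13,\frac23\}$. Modulo $\bz^2$, this is the minimal invariant set found in \cite{DJ12} that is not a cycle.
\end{example}

\begin{example}\label{exirr}
Suppose that the characteristic polynomial of every power $R^\ell$, $\ell\geq1$, is irreducible over $\bq$. This holds for $R=\left[\begin{smallmatrix}2&-1\\1&2\end{smallmatrix}\right]$. The only rational periodic subspaces are then $\{0\}$ and $\br^d$. So every invariant pair of proper subsets of $\bt^d$ satisfies the uncertainty principle. In particular \eqref{eqfup} holds whenever $\#B<N$ and $\#L<N$, since the attractors then have Lebesgue measure zero.
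\end{example}

\end{document}
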